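\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title{Equilibrium in Dynamic Kyle Markets\\ with Arbitrary Gaussian Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When several informed traders meet repeatedly in a Kyle market, each order moves
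the price and also changes what rivals infer from the order flow. A linear
equilibrium is known to exist for one round of trading with general signals, and
for many rounds with symmetric signals. This paper proves existence for any number
of traders, assets, and rounds, including a discounted infinite horizon, and for
every jointly Gaussian information structure. Equilibrium strategies are linear up
to private Gaussian randomization, and they are optimal against all
square-integrable deviations. Randomization cannot be dispensed with: an explicit
market with two traders and two rounds has no pure linear equilibrium. The proof
writes strategies as impulse responses to innovations that a trader's own orders
cannot affect, and bounds trading volume by combining the traders' second-order
conditions with the market maker's zero-profit condition. With a discounted
infinite horizon, every linear equilibrium aggregates all private information.
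\end{abstract}

\section{Introduction}

Large traders seldom hold the same kind of information. One fund knows more than
another, a third learns the news a day late, and each reads the order flow to find
out what the others know. Kyle's model~\cite{Kyle} is the standard description of
such trading. Once its traders are asymmetric and trade more than once, however,
it has not been known in general whether the model has an equilibrium.

The existing results stop at two boundaries. Lambert, Ostrovsky, and
Panov~\cite{LOP} allow essentially arbitrary Gaussian signals, with one asset and
one round. Foster and Viswanathan~\cite{FV96} allow many rounds but require
symmetric signals, and existence in their model was proved only in 2026, by Choi
and Larsen~\cite{CL}. That proof uses symmetry to obtain a scalar recursion. Its
authors note that it does not cover asymmetric information, even the two-trader
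example of~\cite{FV94}.

This paper removes both restrictions. With Kyle's independent liquidity demand, a
linear equilibrium exists for every jointly Gaussian specification of values and
signals. Signals may be multidimensional, nested or non-nested, private or public,
and may arrive at any date. There may be many assets and infinitely many rounds.
Liquidity demand may also be correlated over time and with values and signals,
under conditions that reduce to those of~\cite{LOP} in their setting. Traders must
be allowed to add private Gaussian noise to their orders. Without that allowance
the statement is false.

The starting point is Babichenko's noise-state method~\cite{Bab}. When opponents'
linear rules and filters are held fixed, a player's innovations do not depend on
that player's actions. Strategies can then be written as impulse responses, and
equilibrium becomes a fixed point in deterministic kernels, with no hierarchy of
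beliefs to track. We adjoin to each trader's impulse response the second-moment
matrix of her orders. Expected profit is linear in this pair, and the feasible
pairs form a convex set that does not depend on what the others do. Kakutani's
theorem therefore gives an equilibrium whenever trading volume is capped.

The main work is to remove the cap. A Kyle market has no trading cost. Orders are
restrained only by price impact, which is endogenous and could vanish, and rivals
could take huge offsetting positions that the market maker never sees. We show
that a trader's second-order condition bounds her influence on later prices,
through all other agents' beliefs, in terms of the immediate price impacts. Summing
over traders and using the zero-profit condition then bounds impact costs, one date
at a time. If the impact on some portfolio vanished, its price would already
reflect every signal, which is impossible after finitely many rounds of bounded
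trading.

Section~\ref{sec:example} shows in a two-trader market why randomization is needed.
Section~\ref{sec:model} states the model, and Section~\ref{sec:theory} proves
existence (Theorem~\ref{thm:main}) and derives information aggregation
(Corollary~\ref{cor:agg}). The longer proofs are in the appendices.

\subsection{Related Literature}

The closest results concern competition among informed traders. In one round,
Caball\'e and Krishnan~\cite{CK} study many assets, and~\cite{LOP} proves existence
and uniqueness of linear equilibrium for one asset and general signals. In many
rounds, existence is known for identical signals~\cite{HS} and for symmetric
signals~\cite{FV96,CL}; Back, Cao, and Willard~\cite{BCW} solve the symmetric model
in continuous time. Models with nested, staggered, or recurring signals have been
characterized and computed~\cite{FV94,BM,BST}. The theorem here requires no
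particular signal structure. In exchange it gives neither a formula nor uniqueness,
and it does not reprove that the symmetric model has a pure equilibrium.

Randomized informed trading is known to arise when trades are disclosed~\cite{HHL}
or detected by back-runners~\cite{YZ}. K\"uhn and Lorenz~\cite{KL} prove existence
of mixed equilibria in multi-period Kyle games with one insider and finitely many
values and order sizes, and show that pure equilibria may fail to exist there. In
our example everything is Gaussian and nobody receives a signal about anyone's
order beyond the aggregate flow. The second-order condition that fails is a version
of the no-manipulation condition of Huberman and Stanzl~\cite{HuSt}.

On the side of method, we take from~\cite{Bab} the use of frozen opponent maps,
deviation-invariant innovations, and a fixed point in impulse responses that is
verified against nonlinear deviations. That paper characterizes equilibria of games
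with strictly convex effort costs and does not prove that a fixed point exists.
Invariance of a trader's information under her own deviations is also used
in~\cite{FV96,CL}. In single-agent control, related devices are purified
outputs~\cite{BBN} and optimization over covariance matrices~\cite{Gat}. The new
steps here are the fixed point in these convex coordinates for a whole market and,
above all, the volume bound.

Finally, Ostrovsky~\cite{Ost} shows that equilibrium prices of separable securities
aggregate information in dynamic markets with finitely many states.
Corollary~\ref{cor:agg} is a Gaussian counterpart in which an equilibrium is also
shown to exist.

\section{Randomized trading in a two-trader market}
\label{sec:example}

This section introduces the price-impact kernel in the smallest useful case and
shows that a general existence theorem cannot be stated in pure linear strategies.

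\subsection{Primitives and objectives}

There are two dates and one asset. Let $\psi,\chi,u_1,u_2/\sigma$ be independent
standard normal variables, and let the asset pay
\[
v=\psi+2\chi .
\]
Trader~1 observes $\psi$ before date~1. Trader~2 observes nothing before date~1 and
observes $\psi+\chi$ before date~2. At date~$t$ they submit orders $x^1_t,x^2_t$,
the flow $y_t=x^1_t+x^2_t+u_t$ becomes public, and trade takes place at
$p_t=\E[v\mid y_1,\dots,y_t]$. Trader~$i$ maximizes $\E\sum_t x^i_t(v-p_t)$, taking
the price rule and the rival's rule as given. Write $\F^i_t$ for her information
when she chooses $x^i_t$.

\subsection{Price impact and optimality}

Suppose the price rule and the rival's rule are affine, and let $\lambda_t$ be the
coefficient of $y_t$ in $p_t$. If trader~$i$ submits $(x_1,x_2)$, then
\[
v-p_1=g_1-\lambda_1x_1,\qquad v-p_2=g_2-m_ix_1-\lambda_2x_2,
\]
where $g_1,g_2$ do not depend on her orders. What she learns from the first round,
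$y_1-x_1$, does not depend on them either. The number $m_i$ combines the market
maker's memory of $y_1$ with the rival's reaction to it. Her profit is
\[
x_1g_1+x_2g_2-(\lambda_1x_1^2+m_ix_1x_2+\lambda_2x_2^2).
\]
A best response exists only if the quadratic form is nonnegative, since otherwise
large deterministic orders earn unbounded profits. Thus
\begin{equation}\label{eq:soc}
\lambda_1\ge0,\qquad\lambda_2\ge0,\qquad m_i^2\le4\lambda_1\lambda_2 .
\end{equation}
The first-order conditions are
\begin{equation}\label{eq:foc}
\E[v-p_2\mid\F^i_2]=\lambda_2x^i_2,\qquad
\E[v-p_1-\lambda_1x^i_1-m_ix^i_2\mid\F^i_1]=0 .
\end{equation}
The term $m_ix^i_2$ is the cost of moving other agents' beliefs. It plays the role
of the information wedge of~\cite{Bab}.

\subsection{Failure of pure linear equilibrium}

\begin{prop}[No pure linear equilibrium]\label{prop:nopure}
If $\sigma\ge20$, this market has no equilibrium in which the price rule and both
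traders' orders are affine functions of their observations.
\end{prop}

\begin{proof}
Suppose it has one. Then $x^2_1$ is a constant and $x^1_1$ is a constant plus
$\beta\psi$. Put $\Sigma=1/(1+\beta^2)$. We have $p_1=\E[\psi\mid y_1]$ and
$\lambda_1=\beta\Sigma$, and $\tilde\psi:=\psi-p_1$ has variance $\Sigma$ and is
independent of $(y_1,\chi)$.

If $\lambda_2=0$, then $p_2=p_1$, and trader~1's date-2 condition gives
$\tilde\psi=0$, which is false. So $\lambda_2>0$. Conditioning the date-2
conditions on $y_1$ gives $\E[x^i_2\mid y_1]=0$. Hence, for some $b_1,b_2$,
\[
\lambda_2x^1_2=b_1(\psi-p_1),\qquad
\lambda_2x^2_2=b_2(\psi+\chi-p_1),\qquad p_2=p_1+\lambda_2y_2 .
\]
The arguments of each rule have a nonsingular covariance matrix, so these formulas
identify the rules off the equilibrium path as well. Therefore
$m_1=\lambda_1(1-b_2)$ and $m_2=\lambda_1(1-b_1)$.

Since $v-p_2=(1-b_1-b_2)\tilde\psi+(2-b_2)\chi-\lambda_2u_2$, the date-2 conditions
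give $1-b_1-b_2=b_1$ and $b_1\Sigma+2-b_2=b_2(\Sigma+1)$. So
\[
b_1=\frac{\Sigma}{3\Sigma+4}\in\Bigl(0,\frac17\Bigr],\qquad b_2=1-2b_1>0 .
\]
The same conditions and $\E[(v-p_2)y_2]=0$ give
\begin{equation}\label{eq:lam2}
\lambda_2^2\sigma^2=b_1^2\Sigma+b_2^2(\Sigma+1)\le2(2b_1+b_2)^2=2 .
\end{equation}
Multiply trader~1's date-1 condition by $\psi$, take expectations, and divide by
$\Sigma$. As $m_1=2b_1\lambda_1$, the result is
\begin{equation}\label{eq:beta}
1=\beta^2+2b_1^2\,\lambda_1/\lambda_2 .
\end{equation}
This excludes $\beta=0$, so $\lambda_1>0$ and $0<\beta\le1$. Trader~2's
condition~\eqref{eq:soc} now gives $\lambda_1/\lambda_2\le4/(1-b_1)^2\le49/9$.
By~\eqref{eq:beta}, $\beta^2\ge7/9$, so $\lambda_1\ge\beta/2\ge\sqrt7/6>0.44$.
By~\eqref{eq:lam2}, $\lambda_1\le49\sqrt2/(9\sigma)<0.39$. This is a contradiction.
\end{proof}

Trader~1 expects to lose most of her advantage at date~2, so she trades early and
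makes the first price sensitive to orders. Trader~2 can then push that price in the
thin first round and trade against the distortion in the deep second round. With
pure linear rules this manipulation has unbounded value. Theorem~\ref{thm:main}
shows that the market does have an equilibrium once orders may contain private
noise.

\section{The Dynamic Kyle Market}
\label{sec:model}

\paragraph{Informal description of the market.}
In each round, signals arrive, risk-neutral traders submit market orders, and a
competitive market maker clears their sum together with liquidity demand. The
aggregate flow is then published. Individual orders stay private.

\subsection{Trading and objectives}

There are $n$ traders and dates $t=1,2,\dots$ up to a horizon $T\le\infty$. At
date~$t$, $d_t\le d$ assets are traded. Their values are $v_t\in\R^{d_t}$ and
liquidity demand is $u_t\in\R^{d_t}$. The usual model has $v_t=v$. Discounting
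corresponds to $v_t=\delta^tv$, with prices in present value.

We write $|\cdot|$ for the Euclidean or operator norm,
$\ip XY=\E[X\cdot Y]$, and $\|X\|=\ip XX^{1/2}$. Subscripts $\le t$ and $<t$ denote
histories. Throughout we assume
\begin{equation}\label{eq:Pi}
\Pi:=\sum_t\|u_t\|\,\|v_t\|<\infty ,
\end{equation}
which is automatic when $T<\infty$.

Trader~$i$ submits $x^i_t\in\R^{d_t}$. The order flow is $y_t=u_t+\sum_ix^i_t$, the
price is $p_t$, and the pricing error is $w_t:=v_t-p_t$. Her payoff is
\[
J^i=\sum_t\ip{x^i_t}{w_t}.
\]
If a deviation makes this series diverge, it is credited with the upper limit of
the partial sums.

\subsection{Information structure}

Before round~$t$, trader~$i$ receives a finite-dimensional signal $\theta^i_t$ and
the market maker receives $\theta^0_t$. Let
$\theta_t=(\theta^0_t,\dots,\theta^n_t)$. The family $(v_t,u_t,\theta_t)_t$, which
we call the primitives, is centered and jointly Gaussian. Signals may be empty, and
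different agents' signals may overlap; public news is a component common to all of
them. After deleting redundant coordinates, each single history $\theta^i_{\le t}$
has a nonsingular covariance matrix.

\paragraph{Independent liquidity demand.}
We say that liquidity demand is \emph{independent} if the $u_t$ have nonsingular
covariance matrices and are independent of one another and of all values and
signals. This is the standard specification.

\paragraph{Correlated liquidity demand.}
We also allow correlation, under the following conditions for every~$t$:
\begin{itemize}
\item[(A1)] $\Var(u_{\le t}\mid\theta_{\le t})$ is nonsingular.
\item[(A2)] $\E[v_t\mid\theta_{\le t},u_{<t}]=\E[v_t\mid\theta_{\le t}]$.
\item[(A3)] $\Delta_t:=\Var\bigl(\E[v_t\mid\theta_{\le t}]
-\E[v_t\mid\theta^0_{\le t}]\bigr)$ is nonsingular.
\end{itemize}
In words, pooled signals do not determine liquidity demand, past liquidity demand
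adds nothing to pooled signals as a forecast of value, and the traders' signals add
something to the market maker's about every portfolio. For one asset and one round,
(A2) is empty, and (A1) and (A3) are the two assumptions of~\cite{LOP}.

\subsection{Equilibrium}

A \emph{strategy} of trader~$i$ gives $x^i_t$ as a measurable function of
$(\theta^i_{\le t},y_{<t},\rho)$. Here $\rho$ is any randomization device
independent of the primitives and of the other traders' devices. The strategy is
\emph{admissible} against given rules of the others if each resulting order is
square-integrable.

\begin{defn}[Linear rules]
A strategy is \emph{linear} if $x^i_t$ is a linear function of
$(\theta^i_{\le t},y_{<t},\eta^i_{\le t})$, where the device
$\eta^i=(\eta^i_t)_t$ is a centered Gaussian process. It is \emph{pure} if
$\eta^i=0$. A price rule is \emph{linear} if $p_t$ equals $\lambda_ty_t$ plus a
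linear function of $(\theta^0_{\le t},y_{<t})$, for a matrix $\lambda_t$.
\end{defn}

\begin{defn}[Linear equilibrium]
A linear price rule and a profile of linear strategies form a \emph{linear
equilibrium} if
\begin{itemize}
\item[(i)] prices are \emph{efficient}: $p_t=\E[v_t\mid\theta^0_{\le t},y_{\le t}]$
for every $t$;
\item[(ii)] each series $J^i$ converges, and no admissible strategy gives
trader~$i$ a higher payoff when all other rules are held fixed.
\end{itemize}
\end{defn}

Efficient prices satisfy
\begin{equation}\label{eq:zero}
\|w_t\|\le\|v_t\|,\qquad \E[w_ty_t^\top]=0,\qquad
\sum_i\ip{x^i_t}{w_t}=-\ip{u_t}{w_t}.
\end{equation}

\section{General Theory}
\label{sec:theory}

\begin{thm}[Existence]\label{thm:main}
Let the numbers of traders and assets be arbitrary, and let $T\le\infty$.
\begin{itemize}
\item[(i)] Under {\rm(A1)--(A3)} there is a linear equilibrium in which every
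$\lambda_t$ is invertible.
\item[(ii)] If liquidity demand is independent, there is a linear equilibrium for
every jointly Gaussian specification of values and signals
satisfying~\eqref{eq:Pi}.
\end{itemize}
\end{thm}

Appendix~\ref{app:indep} reduces part~(ii) to part~(i). We assume (A1)--(A3) until
part~(i) is proved.

\paragraph{Best-response closure.}
Fix a linear price rule and linear strategies for all traders other than~$i$. Let
$y^{i\circ}$ and $g^i$ be the order flow and the pricing error that would result if
trader~$i$ never traded. By linearity, if she submits any orders $(x_t)$, then path
by path
\begin{equation}\label{eq:passive}
y_t=y^{i\circ}_t+\sum_{s\le t}\Phi^i_{ts}x_s,\qquad
w_t=g^i_t-\sum_{s\le t}\Lambda^i_{ts}x_s ,
\end{equation}
with deterministic matrices $\Phi^i_{ts}$ and $\Lambda^i_{ts}$. The blocks of
$\Lambda^i$ below the diagonal contain the rivals' reactions and differ across
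traders. The diagonal blocks $\Lambda^i_{tt}=\lambda_t$ are common to all.

Apply Gram--Schmidt orthonormalization to the blocks
$\theta^i_1$, $(y^{i\circ}_1,\theta^i_2)$, $(y^{i\circ}_2,\theta^i_3),\dots$, in
this order. Their coordinates are linearly independent by Lemma~\ref{lem:noise}.
The result is a sequence $z^i_1,z^i_2,\dots$ of independent standard normal vectors
whose dimensions do not depend on the rules. These are trader~$i$'s
\emph{innovations}. Her estimate of the primitives, the noise state of~\cite{Bab},
is a linear function of them.

For finite $N\le T$, stack the first $N$ dates and associate with a strategy its
\emph{kernels}
\[
K=\E[x\,(z^i)^\top],\qquad V=\E[xx^\top].
\]
Define
\[
\D^i_N=\{(K,V):\ K_{ts}=0\text{ for }s>t,\ V=V^\top,\ V\succeq KK^\top\}.
\]
This set does not depend on the rules. It is closed and convex, because
$V\succeq KK^\top$ is equivalent to
$\bigl(\begin{smallmatrix}V&K\\K^\top&I\end{smallmatrix}\bigr)\succeq0$.

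\begin{lem}[Profit is linear in the kernels]\label{lem:br}
The kernels of every admissible strategy lie in $\D^i_N$, and its expected profit
over the first $N$ dates is
\[
U^i_N(K,V)=\tr(G^iK^\top)-\tr(S^iV),
\]
where $G^i=\E[g^i(z^i)^\top]$ and $S^i=\frac12(\Lambda^i+\Lambda^{i\top})$.
Conversely, any square-integrable orders of the form $x_t=f_t(z^i_{\le t},\rho)$
are produced by an admissible strategy.
\end{lem}

\paragraph{Forward closure.}
Each trader's innovations depend on the rules of the others. Causality resolves
this circularity.

\begin{lem}[Kernels determine a market]\label{lem:fwd}
To each $\kappa=(K^i,V^i)_i\in\prod_i\D^i_N$ one can assign linear strategies and
an efficient linear price rule for the first $N$ dates such that
\[
x^i=K^iz^i+\eta^i,\qquad\Var(\eta^i)=V^i-K^iK^{i\top},
\]
where $z^i$ is computed from the other rules in the same profile. In particular,
trader~$i$ has kernels $(K^i,V^i)$. All coefficients and covariances, including
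$G^i$ and $S^i$, are continuous in $\kappa$. Those for dates up to~$t$ depend only
on the blocks of $\kappa$ with indices up to~$t$, and not on~$N$.
\end{lem}

Both lemmas are proved in Appendix~\ref{app:filter}. Write
$U^i_N(\,\cdot\,;\kappa)$ for trader~$i$'s profit in the market assigned
to~$\kappa$.

\paragraph{Capped markets.}
For $R>0$ let $\D^i_{N,R}=\{(K,V)\in\D^i_N:\tr V\le R\}$. Call
$\kappa\in\prod_i\D^i_{N,R}$ an \emph{$(N,R)$-equilibrium} if each $(K^i,V^i)$
maximizes $U^i_N(\,\cdot\,;\kappa)$ over $\D^i_{N,R}$.

\begin{lem}[Equilibrium under a volume cap]\label{lem:cap}
An $(N,R)$-equilibrium exists. In any such equilibrium the profits
$J^i=U^i_N(K^i,V^i;\kappa)$ lie in $[0,\Pi]$, and there are $\gamma_i\ge0$ with
\begin{equation}\label{eq:lagr}
\gamma_iR\le\Pi,\qquad
U^i_N(K,V;\kappa)-\gamma_i\tr V\le\Pi\quad\text{for all }(K,V)\in\D^i_N .
\end{equation}
Moreover $S^i+\gamma_iI\succeq0$.
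\end{lem}

\begin{proof}
The sets $\D^i_{N,R}$ are nonempty, compact, and convex. The function
$U^i_N(K,V;\kappa)$ is jointly continuous and is linear in $(K,V)$. Its maximizers
therefore form a nonempty convex set with closed graph in $\kappa$, and Kakutani's
theorem gives a fixed point.

Not trading is feasible, so $J^i\ge0$. By~\eqref{eq:zero}, $\sum_iJ^i\le\Pi$. The
point $(0,0)$ satisfies the cap strictly, so the Kuhn--Tucker theorem for convex
programs gives $\gamma_i\ge0$ such that
\[
U^i_N(K,V;\kappa)-\gamma_i\tr V\le J^i-\gamma_iR\qquad\text{on }\D^i_N .
\]
Taking $(K,V)=(0,0)$ gives $\gamma_iR\le J^i$, and~\eqref{eq:lagr} follows. Taking
$(K,V)=(0,c\,aa^\top)$ and letting $c\to\infty$ gives
$a^\top(S^i+\gamma_iI)a\ge0$ for every vector~$a$.
\end{proof}

\paragraph{Removing the cap.}
The next statement is the central estimate. It is proved in
Appendix~\ref{app:volume}.

\begin{prop}[Volume bound]\label{prop:vol}
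Fix a date $t$, and consider all $(N,R)$-equilibria with $N\ge t$.
\begin{itemize}
\item[(a)] There is a constant $C_t$, independent of $N$ and $R$, such that
$\|x^i_t\|\le C_t$ for every $i$ in each of them.
\item[(b)] Along any sequence of them with $R\to\infty$, every limit point of
$\lambda_t$ is invertible.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
For each integer $m\ge1$ take an $(N_m,m)$-equilibrium $\kappa^m$, with
$N_m=\min(m,T)$, profits $J^{i,m}$, and pricing errors $w^m_t$. By
Proposition~\ref{prop:vol}(a) and Cauchy--Schwarz, each block of $\kappa^m$ is
bounded in $m$. Pass to a diagonal subsequence along which every block converges
and $J^{i,m}\to j^i$ for every~$i$.

Every finite leading section of the limit $\kappa$ lies in $\prod_i\D^i_N$.
Lemma~\ref{lem:fwd} assigns consistent rules and consistent Gaussian devices to
these sections. This defines linear strategies and efficient prices at all dates.
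Each $\lambda_t$ is invertible by continuity and Proposition~\ref{prop:vol}(b).

Fix a finite $N\le T$ and $(K,V)\in\D^i_N$. Padded with zeros, this pair lies in
$\D^i_{N_m,m}$ for large $m$, so $U^i_N(K,V;\kappa^m)\le J^{i,m}$. In the limit,
$U^i_N(K,V;\kappa)\le j^i$. By Lemma~\ref{lem:br}, every partial sum of the profits
of every admissible strategy is at most~$j^i$.

It remains to show that trader~$i$ earns $j^i$ in the limit profile. Her partial
sums $J^i_N$ satisfy $J^i_N\le j^i$. By~\eqref{eq:zero} and dominated convergence,
with the summable bound $\|u_t\|\|v_t\|$,
\[
\sum_ij^i=-\lim_m\sum_{t\le N_m}\ip{u_t}{w^m_t}
=-\sum_t\ip{u_t}{w_t}=\lim_m\sum_iJ^i_{N_m}.
\]
The nonnegative numbers $j^i-J^i_{N}$ thus have a sum that vanishes at $N=T$ if
$T<\infty$, and tends to zero as $N\to\infty$ otherwise. Hence $J^i=j^i$ for
every~$i$.
\end{proof}

\begin{cor}[Information aggregation]\label{cor:agg}
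Let $T=\infty$ and $v_t=\delta^tv$ with $v\in\R^d$ and $0<\delta<1$. Let liquidity
demand be independent and identically distributed. For every Gaussian signal
structure a linear equilibrium exists, and in every linear equilibrium
\[
\delta^{-t}p_t\longrightarrow\E[v\mid\theta_1,\theta_2,\dots]
\qquad\text{almost surely and in }L^2 .
\]
\end{cor}

The proof is in Appendix~\ref{app:indep}.

\begin{rem}[Where traders randomize]
Let $T<\infty$. In the equilibrium of part~(i), optimality over $V$ gives
$S^i\succeq0$ and $\tr(S^i\Var(\eta^i))=0$. So $\eta^i\in\ker S^i$ almost surely:
traders randomize only along order sequences with zero impact cost. For one asset
and one round, $S^i=\lambda_1>0$ and the equilibrium is pure, as in~\cite{LOP}.
\end{rem}

\begin{rem}[Behavior after a deviation]
Order flows have full support, so a trader can detect only her own deviations. For
$T<\infty$ the equilibrium of part~(i) extends optimally to those histories. She
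can still compute $x^*=K^iz^i+\eta^i$. Writing $q=x-x^*$, her realized profit is
\[
x^*\cdot(g^i-S^ix^*)+q\cdot(g^i-2S^ix^*)-q\cdot S^iq ,
\]
and optimality of $x^*$ gives $\E[(g^i-2S^ix^*)_t\mid z^i_{\le t},\eta^i]=0$. Her
continuation problem is therefore to minimize $q\cdot S^iq$ given $q_{<t}$. Since
$S^i\succeq0$, minimizing successively over $q_T,q_{T-1},\dots$ gives linear
solutions $q_t=L_tq_{<t}$. The rule $x_t=x^*_t+L_tq_{<t}$ agrees with $x^*$ on the
equilibrium path and is optimal after any past orders.
\end{rem}

\begin{rem}[Prices and flows]
If the market maker's signals are public, invertibility of the $\lambda_t$ makes
past prices and past flows equivalent information. The equilibrium of part~(i) is
then also an equilibrium when traders observe prices instead of flows.
\end{rem}

\section{Conclusion}

The discrete-time Gaussian Kyle model has a linear equilibrium however information
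is distributed across traders, assets, and dates, provided traders may randomize.
Pure linear equilibria can fail to exist with two traders and two rounds. The proof
needs no recursion for beliefs. Innovation kernels make the fixed-point problem
convex, and the zero-profit condition keeps its solutions bounded.

We have not determined when the equilibrium is unique, or which asymmetric
structures admit a pure one; the latter question includes the model
of~\cite{FV94}. Our volume bound grows with the number of elapsed rounds and gives
no continuous-time limit. Some further condition is needed for such a limit, since
the continuous-time model with identical signals has no linear equilibrium of the
kind studied in~\cite{BCW}.

\appendix

\section{Filtering and Kernels}
\label{app:filter}

We first record that linear trading cannot cancel liquidity noise, and then prove
Lemmas~\ref{lem:br} and~\ref{lem:fwd}. Let $\eta=(\eta^1,\dots,\eta^n)$.

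\begin{lem}[Nondegenerate order flow]\label{lem:noise}
Assume {\rm(A1)}, and let $s\le t$. For any linear strategies up to date~$s$, the
matrix $\Var(y_{\le s}\mid\theta_{\le t})$ is nonsingular, and so is
$\Var(\theta^i_{\le t},y_{\le s})$ for each $i=0,\dots,n$. If $s=t$, then
\[
\Var(y_t\mid\theta_{\le t},\eta,y_{<t})
=\Omega_t:=\Var(u_t\mid\theta_{\le t},u_{<t})\succ0 .
\]
\end{lem}

\begin{proof}
Substituting the rules forward shows that $y_{\le s}$ equals $Lu_{\le s}$ plus a
linear function of $(\theta_{\le s},\eta_{\le s})$, where $L$ is block lower
triangular with identity blocks on the diagonal. Since $\eta$ is independent of the
primitives,
\[
\Var(y_{\le s}\mid\theta_{\le t})\succeq\Var(y_{\le s}\mid\theta_{\le t},\eta)
=L\Var(u_{\le s}\mid\theta_{\le t})L^\top\succ0 .
\]
Conditioning only on $\theta^i_{\le t}$ leaves at least this variance, and
$\Var(\theta^i_{\le t})$ is nonsingular. This gives the second claim. Given
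$(\theta_{\le t},\eta)$, the histories $y_{<t}$ and $u_{<t}$ determine each other
and determine all date-$t$ orders. This gives the last claim.
\end{proof}

Never trading is a linear strategy, so the lemma also applies to $y^{i\circ}$.

\begin{proof}[Proof of Lemma~\ref{lem:br}]
Drop the index $i$. Under any strategy, $(\theta_{\le t},y_{<t},\rho)$ and
$(\theta_{\le t},y^\circ_{<t},\rho)$ are functions of each other, where $\theta$
now denotes the trader's own signals. Indeed, if this holds at earlier dates, then
both determine $x_{<t}$, and by~\eqref{eq:passive} they determine
$y_{<t}-y^\circ_{<t}$. Hence $x_t$ is a function of $(z_{\le t},\rho)$. The same
recursion recovers $z_{\le t}$ from observations, which proves the converse
statement.

The pair $(g,z)$ is a linear function of the primitives and the other traders'
devices. It is therefore centered Gaussian and independent of $\rho$. For $s>t$,
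$z_s$ is independent of $(z_{\le t},\rho)$, so $K_{ts}=0$. Also
$V-KK^\top=\E[(x-Kz)(x-Kz)^\top]\succeq0$. Finally, $g-Gz$ is centered and
independent of $(z,\rho)$, so $\E[x\cdot g]=\E[x\cdot Gz]=\tr(GK^\top)$. Together
with $\E[x\cdot\Lambda x]=\tr(SV)$ and~\eqref{eq:passive}, this gives the profit
formula.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fwd}]
Take independent centered Gaussian devices with the stated covariances. Because
$K^i$ is block lower triangular, the law of $\eta^i_{\le t}$ depends only on blocks
of $\kappa$ up to~$t$.

Suppose all trading rules before date~$t$ have been defined. For each $i$ they
determine $y^{i\circ}_{<t}$, the matrices $\Phi^i_{sr}$ with $r\le s<t$, and the
Gram--Schmidt map from $(\theta^i_{\le t},y^{i\circ}_{<t})$ to $z^i_{\le t}$.
Trader~$i$'s date-$t$ rule is as follows. She computes her past orders from her
earlier rules, recovers $y^{i\circ}_{<t}$ from~\eqref{eq:passive}, computes
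$z^i_{\le t}$, and submits $\sum_{s\le t}K^i_{ts}z^i_s+\eta^i_t$. This is linear in
$(\theta^i_{\le t},y_{<t},\eta^i_{\le t})$. The date-$t$ price rule is the linear
regression of $v_t$ on $(\theta^0_{\le t},y_{\le t})$, which is efficient by joint
normality. Since $\eta^i$ does not enter $z^i$, trader~$i$ has kernels $(K^i,V^i)$.

Every variable so constructed is linear in the primitives and $\eta$, whose joint
covariance is continuous in $\kappa$. The coefficients arise from sums, products,
and the Cholesky factors and inverses of covariance matrices that are nonsingular
by Lemma~\ref{lem:noise}. They are therefore continuous in $\kappa$. No step at
date~$t$ uses a later block of $\kappa$.
\end{proof}

\section{The Volume Bound}
\label{app:volume}

We prove Proposition~\ref{prop:vol}. The first two subsections give estimates valid
in every $(N,R)$-equilibrium. The third shows that price impact cannot degenerate.

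\subsection{Deviations at a single date}

Let $Q^i=S^i+\gamma_iI\succeq0$ be as in Lemma~\ref{lem:cap}. Its diagonal blocks
are $Q^i_{tt}=\frac12(\lambda_t+\lambda_t^\top)+\gamma_iI$. For a random vector $h$
put
\[
[h]_{i,t}=\ip h{Q^i_{tt}h}^{1/2},\qquad a^i_t=[x^i_t]_{i,t}.
\]
Let $\mathcal H^i_t$ be the space of square-integrable $\R^{d_t}$-valued functions
of $(z^i_{\le t},\eta^i)$. It contains every $\R^{d_t}$-valued linear function of
$x^i_t$ and $\theta^i_{\le t}$.

For $h\in\mathcal H^i_t$ and $c\in\R$, trader~$i$ can submit $ch$ at date~$t$ and
nothing at other dates. Lemma~\ref{lem:br} and~\eqref{eq:lagr} give
$c\ip h{g^i_t}-c^2[h]_{i,t}^2\le\Pi$. As $c$ is arbitrary,
\[
|\ip h{g^i_t}|\le2\sqrt\Pi\,[h]_{i,t}.
\]
For $s<t$ we have $\Lambda^i_{ts}=2Q^i_{ts}$. The Cauchy--Schwarz inequality for
the positive semidefinite form $Q^i$ therefore bounds the effect of past orders:
\[
|\ip h{\Lambda^i_{ts}x^i_s}|\le2\,a^i_s\,[h]_{i,t}.
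\]
By~\eqref{eq:passive},
$w_t+\lambda_tx^i_t=g^i_t-\sum_{s<t}\Lambda^i_{ts}x^i_s$. Hence
\begin{equation}\label{eq:star0}
|\ip h{w_t+\lambda_tx^i_t}|\le\Bigl(2\sqrt\Pi+2\sum_{s<t}a^i_s\Bigr)[h]_{i,t}
\qquad(h\in\mathcal H^i_t).
\end{equation}

\subsection{Summing over traders}

Define $B_1=2\sqrt\Pi$ and $B_{t+1}=B_t+2(4\Pi+nB_t^2)^{1/2}$. We claim that the
factor in parentheses in~\eqref{eq:star0} is at most $B_t$. This holds at $t=1$.
Suppose it holds at~$t$. Take $h=x^i_t$, sum over $i$, and use~\eqref{eq:zero}:
\[
\sum_i\ip{x^i_t}{\lambda_tx^i_t}\le B_t\sum_ia^i_t+\ip{u_t}{w_t}
\le B_t\sum_ia^i_t+\Pi .
\]
The proof of Lemma~\ref{lem:cap} gave $\gamma_iR\le J^i$ and $\sum_iJ^i\le\Pi$, so
$\sum_i\gamma_i\|x^i_t\|^2\le\Pi$. Adding the two bounds,
\[
\sum_i(a^i_t)^2\le2\Pi+B_t\sum_ia^i_t
\le2\Pi+\tfrac n2B_t^2+\tfrac12\sum_i(a^i_t)^2 .
\]
Thus $a^i_t\le(4\Pi+nB_t^2)^{1/2}$, which gives the claim at $t+1$. We have shown
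\begin{equation}\label{eq:star}
|\ip h{w_t+\lambda_tx^i_t}|\le B_t\,[h]_{i,t}\qquad(h\in\mathcal H^i_t),
\end{equation}
with $B_t$ independent of $N$ and $R$.

Taking $h=\lambda_tx^i_t$ in~\eqref{eq:star}, and using
$|Q^i_{tt}|\le|\lambda_t|+\Pi/R$, gives
\begin{equation}\label{eq:lamx}
\|\lambda_tx^i_t\|\le\|v_t\|+B_t\bigl(|\lambda_t|+\Pi/R\bigr)^{1/2}.
\end{equation}
By Lemma~\ref{lem:noise},
$\Var(p_t\mid\theta_{\le t},\eta,y_{<t})=\lambda_t\Omega_t\lambda_t^\top$. So
\begin{equation}\label{eq:lamb}
\tr(\lambda_t\Omega_t\lambda_t^\top)\le\|p_t\|^2\le\|v_t\|^2 ,
\end{equation}
and $\lambda_t$ is bounded uniformly in $N$ and $R$.

\subsection{Nondegeneracy of price impact}

We prove (a) and (b) together by induction on $t$. Assume (a) at all dates
before~$t$; for $t=1$ this is no assumption.

\paragraph{Proof of (b) at date $t$.}
Take a sequence of equilibria with $R\to\infty$ and $\lambda_t\to\bar\lambda$, and
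suppress the sequence index. By the induction hypothesis, we may pass to a
subsequence along which all blocks of $\kappa$ before date~$t$ converge. Suppose
that $e^\top\bar\lambda=0$ for a unit vector $e$. Put
\[
f=\lambda_t^\top e,\qquad\omega=e\cdot w_t,\qquad\xi_i=f\cdot x^i_t .
\]
Then $f\to0$, and $e^\top Q^i_{tt}e=f\cdot e+\gamma_i\to0$ because
$\gamma_i\le\Pi/R$. Apply~\eqref{eq:star} with $h=\zeta e$, where $\zeta$ is any
square-integrable scalar function of $(z^i_{\le t},\eta^i)$. This gives
\begin{equation}\label{eq:small}
|\E[\zeta(\omega+\xi_i)]|\le\varepsilon\|\zeta\|,\qquad
\varepsilon:=B_t\max_i(e^\top Q^i_{tt}e)^{1/2}\to0 .
\end{equation}

We first show that $\|\xi_i\|\to0$. This needs an argument, since $x^i_t$ is not
yet known to be bounded. We have $\sum_i\xi_i=f\cdot y_t-f\cdot u_t$, and $\omega$
is orthogonal to $y_t$ by~\eqref{eq:zero}. Taking $\zeta=\xi_i$
in~\eqref{eq:small} and summing,
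\[
\sum_i\|\xi_i\|^2\le\varepsilon\sum_i\|\xi_i\|+\E[\omega\,f\cdot u_t]
\le\varepsilon\sum_i\|\xi_i\|+|f|\,\|u_t\|\,\|v_t\| .
\]
Hence $\|\xi_i\|\to0$ for every $i$, and so $\|f\cdot y_t\|\to0$.

Now consider the market maker's error before the round,
\[
r=e\cdot v_t-\E[e\cdot v_t\mid\theta^0_{\le t},y_{<t}].
\]
By the tower property and the form of the price rule,
\[
r-\omega=f\cdot y_t-\E[f\cdot y_t\mid\theta^0_{\le t},y_{<t}],
\]
so $\|r-\omega\|\to0$. It follows from~\eqref{eq:small} that $\E[\zeta r]\to0$ for
every coordinate $\zeta$ of every $\theta^i_{\le t}$ with $i\ge1$. By construction,
$r$ is orthogonal to $\theta^0_{\le t}$ and $y_{<t}$.

By Lemma~\ref{lem:fwd}, the covariance matrix of $(v_t,\theta_{\le t},y_{<t})$
converges to that of $(v_t,\theta_{\le t},\bar y_{<t})$, where $\bar y$ is the flow
under the limiting linear rules for dates before~$t$. By Lemma~\ref{lem:noise},
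$\Var(\theta^0_{\le t},\bar y_{<t})$ is nonsingular. So the regression coefficients
in $r$ converge, say to $(\alpha,\beta)$, and
\[
e\cdot v_t-\alpha\cdot\theta^0_{\le t}-\beta\cdot\bar y_{<t}
\]
is orthogonal to all of $(\theta_{\le t},\bar y_{<t})$. By joint normality,
\[
\alpha\cdot\theta^0_{\le t}+\beta\cdot\bar y_{<t}
=\E[e\cdot v_t\mid\theta_{\le t},\bar y_{<t}]
=\E[e\cdot v_t\mid\theta_{\le t}].
\]
The second equality follows from (A2), because $\bar y_{<t}$ is a function of
$\theta_{<t}$, $u_{<t}$, and independent devices. Thus
$\Var(\beta\cdot\bar y_{<t}\mid\theta_{\le t})=0$, and Lemma~\ref{lem:noise} forces
$\beta=0$. Then $\E[e\cdot v_t\mid\theta_{\le t}]$ is a function of
$\theta^0_{\le t}$, so $e^\top\Delta_te=0$. This contradicts (A3) and proves (b).

\paragraph{Proof of (a) at date $t$.}
If (a) fails, there is a sequence of equilibria along which $\|x^i_t\|\to\infty$
for some~$i$. Then $R\to\infty$, since $\|x^i_t\|^2\le R$. By~\eqref{eq:lamb} and
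(b), $\lambda_t$ converges along a subsequence to an invertible matrix.
By~\eqref{eq:lamx}, $\|\lambda_tx^i_t\|$ stays bounded, and hence so does
$\|x^i_t\|$ along that subsequence. This contradiction completes the
induction.\qed

\section{Independent Liquidity Demand}
\label{app:indep}

Independent liquidity demand satisfies (A1) and (A2). We show that (A3) can then be
dropped, and we prove the aggregation result.

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

Let $M_t=\Var(u_t)^{1/2}O_t$, with $O_t$ orthogonal and chosen so that
$M_t^\top\Delta_tM_t$ is diagonal. Multiply all date-$t$ quantities by $M_t^{-1}$,
and all date-$t$ values and prices by $M_t^\top$. Profits, information, and
efficiency of prices are unchanged. Since $|M_t|\le\|u_t\|$, the sum
in~\eqref{eq:Pi} grows by a factor of at most $\sqrt d$. We may therefore assume
that $u_t$ is standard normal and $\Delta_t$ is diagonal.

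Call an asset \emph{active} at date~$t$ if its diagonal entry in $\Delta_t$ is
positive, and \emph{idle} otherwise. The market in active assets satisfies
(A1)--(A3), so it has a linear equilibrium by part~(i). Dates with no active asset
are permitted, since every statement about orders and prices at such a date is
empty. Extend this equilibrium as follows. Nobody trades idle assets, all rules
ignore idle flows, and an idle asset with value $v'_t$ is priced at
$\E[v'_t\mid\theta^0_{\le t}]$.

On the equilibrium path, idle flows are idle liquidity demand. They are independent
of values, signals, and the whole active market, so active prices remain efficient.
For an idle asset and any independent devices,
\[
\E[v'_t\mid\theta_{\le t},u_{\le t},\text{devices}]
=\E[v'_t\mid\theta_{\le t}]=\E[v'_t\mid\theta^0_{\le t}].
\]
So idle prices are efficient, and every admissible order in an idle asset earns
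zero in expectation. Such an order affects no price and no rival's order. A
deviator who observes idle flows learns from them only idle liquidity demand, which
can be counted as part of her device. Her active orders are thus an admissible
strategy in the active market, and she cannot gain.\qed

\subsection{Proof of Corollary~\ref{cor:agg}}

Condition~\eqref{eq:Pi} holds, so existence follows from
Theorem~\ref{thm:main}(ii). Fix any linear equilibrium. The process
$P_t=\delta^{-t}p_t$ is a martingale bounded in $L^2$, so it converges almost
surely and in $L^2$ to some $P_\infty$. As in~\eqref{eq:lamb},
\[
\delta^{-2t}\tr\bigl(\lambda_t\Var(u_1)\lambda_t^\top\bigr)
\le\|P_t-P_{t-1}\|^2\to0 ,
\]
so $|\lambda_t|=o(\delta^t)$.

Each trader's expected profit from date~$t$ onward is nonnegative, since she could
stop trading. By~\eqref{eq:zero} these profits sum to at most $C\delta^t$ for a
constant $C$. Let $h$ be any square-integrable order that trader~$i$ can submit at
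date~$t$. She could follow her strategy before~$t$, submit $ch$, and stop. Hence
\[
c\ip h{w_t+\lambda_tx^i_t}-c^2|\lambda_t|\,\|h\|^2\le C\delta^t
\qquad\text{for all }c\in\R,
\]
and therefore
\begin{equation}\label{eq:tail}
|\ip h{w_t+\lambda_tx^i_t}|\le2(C\delta^t|\lambda_t|)^{1/2}\|h\|
=o(\delta^t)\|h\| .
\end{equation}
Take $h=\lambda_tx^i_t$, sum over $i$, and use~\eqref{eq:zero}:
\[
\sum_i\|\lambda_tx^i_t\|^2
\le o(\delta^t)\sum_i\|\lambda_tx^i_t\|+\ip{\lambda_tu_t}{w_t}.
\]
The last term is $o(\delta^{2t})$, so $\|\lambda_tx^i_t\|=o(\delta^t)$.

Now let $h$ be a fixed linear function of finitely many of trader~$i$'s signals.
Dividing~\eqref{eq:tail} by $\delta^t$ and letting $t\to\infty$ gives
$\ip h{v-P_\infty}=0$. By efficiency, $v-P_\infty$ is also orthogonal to the market
maker's signals and to $P_\infty$. It is thus orthogonal to $\hat v-P_\infty$,
where $\hat v=\E[v\mid\theta_1,\theta_2,\dots]$. The residual $v-\hat v$ is
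independent of all signals, liquidity demands, and devices, so it too is orthogonal
to $\hat v-P_\infty$. Subtracting gives $\|\hat v-P_\infty\|^2=0$.\qed

\end{document}
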